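\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\setenumerate{label=(\arabic*),font=\normalfont}

\begin{document}

\title[Non-liftable projective Calabi--Yau threefolds]{Non-liftable projective Calabi--Yau threefolds in characteristic at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J32, 14J28, 14G17.}

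\begin{abstract}
Let $p$ be a prime with $5\le p\le 41$, or let $p=53$ or $61$.
We construct a smooth projective Calabi--Yau threefold in characteristic $p$ whose third Betti number vanishes.
Such a threefold has no lifting to characteristic zero.
It is obtained by dividing a pencil of supersingular K3 surfaces by a Coxeter element of order $(p-1)/2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lifting Calabi--Yau varieties}
A \emph{Calabi--Yau threefold} is a smooth projective threefold $X$ with $\omega_X\simeq\cO_X$ and $H^1(\cO_X)=H^2(\cO_X)=0$.
Its two-dimensional analogue, a K3 surface, always lifts from characteristic $p$ to characteristic zero by a theorem of Deligne \cite{Del81}.
In dimension three there is a topological obstruction.
The volume form forces $b_3\geq 2$ in characteristic zero, whereas $b_3$ can vanish in characteristic $p$:

\begin{theorem}[{\cite{Hir99,Sch04}}]
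In characteristics $2$ and $3$ there are Calabi--Yau threefolds with $b_3=0$.
\end{theorem}

Further examples in these two characteristics appear in \cite{HIS07,Schoen09,CvS09}.
For larger primes, the published examples that we know relax either projectivity or the dimension.
Cynk and van Straten \cite{CvS09} and Cynk and Sch\"utt \cite{CS12} obtain algebraic spaces as small resolutions of nodal threefolds.
Achinger and Zdanowicz \cite{AZ21} obtain projective varieties of dimension $2p$.
This leaves the following question (cf.\ \cite{Eke03}):

\begin{question}\label{q:main}
Is there a non-liftable projective Calabi--Yau threefold in some characteristic $p\geq5$?
\end{question}

\subsection{Main theorem}
The answer is affirmative:

\begin{theorem}[Vanishing third Betti number]\label{thm:main}
Let $k$ be an algebraically closed field of characteristic
\[
p\in\{5,7,11,13,17,19,23,29,31,37,41,53,61\}.
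\]
Then there is a Calabi--Yau threefold $X$ over $k$ such that
\begin{enumerate}
\item $b_3(X)=0$;
\item $X$ is simply connected, and $H^0(\Omega^1_X)=H^0(\Omega^2_X)=0$;
\item $X$ is fibered over $\bP^1$ by supersingular K3 surfaces, with exactly two singular fibers, and these have only rational double points.
\end{enumerate}
\end{theorem}

\begin{corollary}[Non-liftability]\label{cor:main}
The threefold $X$ has no formal lifting to a complete Noetherian local ring $A$ with residue field $k$ in which $p$ is not nilpotent.
\end{corollary}

\subsection{The construction}
The closest published work is Schr\"oer's \cite{Sch04}.
He applies the Kummer construction to Moret-Bailly's pencil of abelian surfaces \cite{MB81}.
For odd $p$ this gives a smooth pencil of supersingular K3 surfaces whose Hodge bundle has degree $p-1$.
The total space is Calabi--Yau exactly when this degree is $2$, that is, when $p=3$.
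See \cite{BL18,BPZ26} for more on such pencils.

We lower the degree by dividing the pencil by a cyclic group of order $m=(p-1)/2$.
A generator fixes two points of the base.
We arrange that at each of them it acts as a Coxeter element of a configuration of $(-2)$-curves.
Once these curves are contracted, the group fixes both fibers pointwise, so the quotient has no multiple fibers.
The quotient is smooth because $m$ is the largest degree of a basic invariant of the Weyl group.
Apart from lattice theory, the tools are Ogus' Torelli theorem and the theory of simultaneous resolution.

\subsection{Questions}
We do not settle the following stronger problem:

\begin{question}
Do non-liftable Calabi--Yau threefolds exist in infinitely many characteristics?
\end{question}

The present method cannot answer it, since a root lattice on a K3 surface has bounded Coxeter number.

\subsection{Outline of the paper}
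Section~\ref{sect:prelim} recalls the period map and proves a local smoothness criterion.
Section~\ref{sect:lattice} constructs the lattices.
Section~\ref{sect:pencil} constructs the pencil and its automorphism.
Section~\ref{sect:proof} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\subsection*{Conventions}
The field $k$ is algebraically closed of characteristic $p\geq5$.
\begin{itemize}
\item For a lattice $L$, we write $L^\vee$ for its dual, $L_\ell=L\otimes\bZ_\ell$ and $L_\bQ=L\otimes\bQ$.
\item A \emph{root} is a vector of square $-2$. Root lattices are negative definite.
\item $\Phi_m$ is the $m$-th cyclotomic polynomial, and $\zeta_m$ is a root of it.
\item Betti numbers are $\ell$-adic, with $\ell\neq p$.
\end{itemize}

\section{Preliminaries}\label{sect:prelim}

\subsection{Periods of supersingular K3 surfaces}
A \emph{supersingular K3 lattice of Artin invariant $\sigma$} is an even lattice $N$ of signature $(1,21)$ with $N^\vee/N\simeq(\bZ/p)^{2\sigma}$.
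The space $V=pN^\vee/pN$ carries the non-degenerate, non-split form $(x\cdot y)/p$.
Let $\varphi$ be the Frobenius of $V\otimes k$.
A totally isotropic subspace $K\subset V\otimes k$ of dimension $\sigma$ is \emph{characteristic} if $K+\varphi K$ has dimension $\sigma+1$.
These subspaces form a smooth projective scheme $M_N$ of dimension $\sigma-1$.
Put
\[
N(K)=\{x\in N^\vee \mid px \bmod pN\in K\}.
\]
An \emph{$N$-marking} of a family of K3 surfaces is an isometric map from $N$ to its relative Picard group.

\begin{theorem}[{Ogus \cite{Ogu79,Ogu83}}]\label{thm:Ogus}
The $N$-marked K3 surfaces have a fine moduli space $S_N$, and there is an \'etale surjective period map $S_N\to M_N$, equivariant for $O(N)$.
Moreover:
\begin{enumerate}
\item\label{O1} A surface $Y$ with period $K$ has $\NS(Y)=N(K)$. An automorphism of $Y$ acting trivially on $\NS(Y)$ is the identity.
\item\label{O2} Let $t\mapsto K_t$ be a morphism from a smooth curve $T$ to $M_N$. Let $h\in N$ have positive square and be orthogonal to no root of any $N(K_t)$. Then, up to unique isomorphism, there is exactly one $N$-marked family over $T$ with this period map on which $h$ is relatively ample.
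\item\label{O3} If $Y$ has period $K$, then the Chern class map $N\otimes k\to H^2_{\mathrm{dR}}(Y)$ has kernel $\varphi K$ and sends $K$ onto $H^0(\Omega_Y^2)$.
\end{enumerate}
\end{theorem}

Assertion \ref{O2} is a case of \cite[Theorem III$'$]{Ogu83}, which identifies $S_N$ with the space of characteristic subspaces equipped with ample cones.

\begin{lemma}[Classes that do not deform]\label{lem:transverse}
Assume that $\sigma=2$ and $N(K)\neq N$.
Let $Y$ have period $K$, and consider a non-trivial $N$-marked deformation of $Y$ over $k[t]/(t^2)$.
Then no class in $N(K)\setminus N$ extends to it.
\end{lemma}

\begin{proof}
The lattice $N(K)$ has Artin invariant $1$ and contains $N$ with index $p$.
If such a class extended, then the deformation would be $N(K)$-marked.
It would then be trivial, because $S_{N(K)}$ is \'etale over $k$.
\end{proof}

\subsection{Simultaneous resolution}
Let $f(x,y,z)=0$ be a rational double point with Weyl group $W$, rank $r$ and Coxeter number $m$.
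Assume that $p>m$, so that $p\nmid|W|$.
We may take $f$ weighted homogeneous of degree $m$, with positive weights of sum $m+1$.
Let $g_1=1,g_2,\dots,g_r$ be a monomial basis of its Jacobian algebra, and put $d_i=m-\deg g_i$.
Then $d_1=m$, and $0<d_i<m$ for $i>1$.

\begin{theorem}[{Brieskorn--Grothendieck; \cite{Art74,Slo80,SB01}}]\label{thm:Brieskorn}
Let $\mathfrak h$ be the reflection representation of $W$ over $k$.
The formal neighborhood of $0\in\mathfrak h$ is the base of a miniversal deformation of the minimal resolution.
This deformation blows down to $f+\sum s_ig_i=0$, where $s_1,\dots,s_r$ are homogeneous generators of $k[\mathfrak h]^W$ of degrees $d_1,\dots,d_r$.
\end{theorem}

\begin{lemma}[Smoothness criterion]\label{lem:smooth}
Let $v\in k[[x,y,z,t]]$.
Assume that $f+t^mv=0$ has a simultaneous minimal resolution over $k[[t]]$ which is non-trivial modulo $t^2$.
Then $v$ is a unit.
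\end{lemma}

\begin{proof}
For any equation $F$ of the family with $F\equiv f \bmod t$, put
\[
J_F=k[[x,y,z,t]]/(F_x,F_y,F_z),\qquad B=J_F/(F).
\]
The ring $J_F$ is free over $k[[t]]$ with basis $g_1,\dots,g_r$.
The $k[[t]]$-algebra $B$ defines the relative singular scheme, so it does not depend on the equation or on the coordinates.
Since the family is trivial modulo $t^m$, the ring $B/t^m$ is free of rank $r$ over $k[t]/(t^m)$.
Hence $F\in t^mJ_F$ for every such $F$.

By Theorem~\ref{thm:Brieskorn} we may take $F=f+\sum s_i(a(t))g_i$, where $a(t)=a_1t+\cdots$ is an arc in $\mathfrak h$ with $a_1\neq0$.
Euler's identity gives
\[
F=\sum_i \frac{d_i}{m}\,s_i(a(t))\,g_i\quad\text{in } J_F.
\]
Thus every $s_i(a(t))$ is divisible by $t^m$, and so $s_i(a_1)=0$ for $i>1$.
The only common zero of the $s_i$ is the origin, so $s_1(a_1)\neq0$.
Therefore $F$ is $t^m$ times a unit of $J_F$, and $t^m=0$ in $B$.

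Now take $F=f+t^mv$, and let $E$ be the weighted Euler vector field.
Then $F=t^m(v-Ev/m)$ in $J_F$.
Since $J_F$ has no $t$-torsion and $t^m\in(F)$, the element $v-Ev/m$ is a unit.
As $Ev$ vanishes at the origin, $v$ is a unit too.
\end{proof}

\section{Lattices}\label{sect:lattice}
In this section we construct a supersingular K3 lattice of Artin invariant two with an isometry of order $m=(p-1)/2$.
From now on, $p$ is one of the primes in Theorem~\ref{thm:main}, and $R$ is the following root lattice, whose components have Coxeter number $m$:
\[
\begin{array}{c|ccccccccccccc}
p&5&7&11&13&17&19&23&29&31&37&41&53&61\\ \hline
m&2&3&5&6&8&9&11&14&15&18&20&26&30\\
R&A_1^2&A_2&A_4&D_4&D_5&A_8&A_{10}&D_8&A_{14}&E_7&D_{11}&D_{14}&E_8
\end{array}
\]
Let $c$ be a Coxeter element of $R$.
It is diagonalizable over $\bZ_p$, since $p\equiv1 \bmod m$.
If $R$ is irreducible, then every primitive $m$-th root of unity is a simple eigenvalue of $c$.
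In characteristic zero, the corresponding eigenvectors are orthogonal to no root \cite[Chapter V, \S6]{Bou68}.

\subsection{Neighbors of root lattices}

\begin{proposition}[An isometric neighbor]\label{prop:neighbor}
There exist an isometry $u$ of $R_\bQ$ and isotropic vectors $e,e'\in R_p$ with $e\cdot e'=1$ such that
\begin{enumerate}
\item $ce=ne$ and $ce'=n^{-1}e'$ for a primitive $m$-th root of unity $n\in\bZ_p$;
\item $uR_\ell=R_\ell$ for every prime $\ell\neq p$;
\item $uR_p=\bZ_p\,p^{-1}e\oplus\bZ_p\,pe'\oplus\langle e,e'\rangle^\perp$;
\item\label{N4} $\delta\cdot e\not\equiv0 \bmod p$ for every root $\delta\in R$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $p=5$, then $c=-1$.
Identify $R$ with $\bZ[i]$ and take $u=(2+i)/(2-i)$, with $e$ and $e'$ its eigenvectors.
Modulo $5$, the vector $e$ is proportional to $(1,\pm2)$, so \ref{N4} holds.

Assume that $p>5$.
For each $m$ in the table, $\bQ(\zeta_m)$ has class number one \cite{MM76}, and $p$ splits completely in it.
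Let $\varpi$ generate a prime above $p$.
Write the minimal polynomial of $c$ as $\Phi_m\Psi$.
Then
\[
\bZ[c]=\bZ[\zeta_m]\times_{Q}\bZ[x]/(\Psi),\qquad Q=\bZ[x]/(\Phi_m,\Psi).
\]
All these rings carry the involution $\bar x=x^{-1}$, which on $\bZ[c]$ is the adjoint.
The ring $Q$ is finite of order prime to $p$, so $\varpi$ is invertible in it.
We claim that $\varpi/\bar\varpi\in Q$ is the image of some $b\in\bZ[x]/(\Psi)$ with $b\bar b=1$.
\begin{itemize}
\item For $A_2$, $A_4$, $A_{10}$ and $E_8$, we have $\Psi=1$ and there is nothing to prove.
\item For $D_4$, $D_5$, $D_8$, $D_{14}$ and $E_7$, we have $\Psi=x+1$. The involution is trivial on $Q$, so we take $b=1$.
\item For $A_8$, we have $\Psi=\Phi_3$ and $Q=\bZ[\zeta_3]/(3)$. Every unit of $Q$ has the form $\pm x^j$.
\item For $D_{11}$, we have $\Psi=(x^2+1)(x+1)$ and $Q=\bZ[i]/(5)$. Its four elements of norm one are the powers of $x$.
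\item For $A_{14}$, we have $\bZ[x]/(\Psi)=\bZ[\zeta_3]\times\bZ[\zeta_5]$ and $Q=\bF_{25}\times\bF_{81}$. The norm-one groups of the factors have orders $6$ and $10$, and are generated by $-\zeta_3$ and $-\zeta_5$.
\end{itemize}
Thus $u=(\varpi/\bar\varpi,b)$ belongs to $\bZ[1/p][c]$ and satisfies $u\bar u=1$.
So it is an isometry, and (2) holds.
On the eigenspaces of $c$ in $R_p$ it acts by units, except on two dual eigenlines, where it has valuations $-1$ and $1$.
Generators $e$ and $e'$ of these lines give (1) and (3).

Let $R'\subset R$ be spanned by the roots $\delta$ with $\delta\cdot e\equiv0 \bmod p$.
It is a $c$-stable root lattice.
Its discriminant is prime to $p$, because its rank is less than $p-1$.
Hence $R'_p$ is an orthogonal direct summand of $R_p$.
It does not contain $e'$, since $e\cdot e'=1$.
As $n^{-1}$ is a simple eigenvalue, it does not occur in $R'_p$, and so $e$ is orthogonal to $R'_p$.
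But $e$ is orthogonal to no root.
Therefore $R'=0$, which is \ref{N4}.
\end{proof}

\subsection{A K3 lattice of Artin invariant two}

\begin{lemma}
The lattice $R$ embeds primitively into a supersingular K3 lattice $N^+$ of Artin invariant one.
\end{lemma}

\begin{proof}
Let $q$ be the discriminant form of such a K3 lattice, let $q_R$ be that of $R$, and let $r\leq14$ be the rank of $R$.
The form $q\oplus(-q_R)$ has length at most $2$ and signature $r-20$ modulo $8$.
By \cite[Corollary 1.10.2]{Nik80}, it is the discriminant form of an even lattice of signature $(1,21-r)$.
Gluing this lattice to $R$ along $q_R$ gives $N^+$.
\end{proof}

Being a product of reflections, $c$ extends to $N^+$ and is trivial on $R^\perp$.
Write $N_p^+=\bZ_pe\oplus\bZ_pe'\oplus P$, where $P=\langle e,e'\rangle^\perp$.
Let $N$ and $N^-$ be the lattices which agree with $N^+$ away from $p$ and satisfy
\[
N_p=\bZ_pe\oplus\bZ_p\,pe'\oplus P,\qquad N^-_p=\bZ_p\,p^{-1}e\oplus\bZ_p\,pe'\oplus P.
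\]
They are $c$-stable supersingular K3 lattices of Artin invariants $2$ and $1$.
By Proposition~\ref{prop:neighbor},
\begin{equation}\label{eq:roots}
N^+\cap R_\bQ=R,\qquad N^-\cap R_\bQ=uR,\qquad N\cap R_\bQ \text{ has no roots.}
\end{equation}

\subsection{The period line}
The space $V=pN^\vee/pN$ is the orthogonal sum of two planes.
One is hyperbolic, with basis the classes $\epsilon$ and $\epsilon'$ of $e$ and $pe'$.
The other is anisotropic and is fixed pointwise by $c$.
Over $k$ the latter has a hyperbolic basis $a,a'$ which is interchanged by $\varphi$.
The subspaces
\[
K_t=\langle \epsilon'+ta,\ a'-t\epsilon\rangle\quad(t\in k),\qquad K_\infty=\langle a,\epsilon\rangle
\]
form a component $C\simeq\bP^1$ of $M_N$.
The isometry $c$ acts on $C$ by $\gamma\colon t\mapsto nt$, which has order $m$.

We have $N(K_0)=N^+$ and $N(K_\infty)=N^-$.
If $t\neq0,\infty$, then $K_t\cap\langle\epsilon,\epsilon'\rangle=0$, and hence
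\begin{equation}\label{eq:generic}
N(K_t)\cap R_\bQ=N\cap R_\bQ .
\end{equation}

\section{A pencil with a cyclic symmetry}\label{sect:pencil}
In this section we realize $C$ by a family of K3 surfaces and lift $\gamma$ to a contraction of this family.

\subsection{The pencil}
The hyperplanes orthogonal to the roots of $N^\vee$ are locally finite among the vectors of positive square.
So we can choose $h\in N\cap R^\perp$ with $h^2>0$ such that every root of $N^\vee$ orthogonal to $h$ lies in $R_\bQ$.
We can also choose $h'\in N$, close to the ray of $h$, which is orthogonal to no root of $N^\vee$ and is separated from $h$ by none.

By Theorem~\ref{thm:Ogus}~\ref{O2}, there is an $N$-marked smooth projective family
\[
\rho\colon\sY\to C
\]
with periods $K_t$ on which $h'$ is relatively ample.
The class $h$ is represented by a line bundle $H$ on $\sY$, which is nef and big on every fiber $Y_t$.
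Its positive powers have no higher cohomology on $Y_t$, and it is semiample there \cite{SD74}.
Therefore
\[
\sZ=\Proj_C\bigoplus_{j\geq0}\rho_*H^{\otimes j}
\]
is flat and projective over $C$, and its fiber $Z_t$ is the contraction of the $(-2)$-curves of $Y_t$ orthogonal to $h$.
By \eqref{eq:roots} and \eqref{eq:generic}, the morphism $\sY\to\sZ$ is an isomorphism over $C^\circ=C\setminus\{0,\infty\}$.
Both $Z_0$ and $Z_\infty$ have rational double points of type $R$.

\begin{lemma}[Hodge degree]\label{lem:degree}
The line bundle $\lambda=\rho_*\omega_{\sY/C}$ has degree $p-1$.
\end{lemma}

\begin{proof}
Let $K\subset V\otimes\cO_C$ be the tautological bundle.
By Theorem~\ref{thm:Ogus}~\ref{O3}, we have $\lambda\simeq K/(K\cap\varphi K)$.
The given basis of $K_t$ shows that $K\simeq\cO(-1)^{\oplus2}$.
Since $\varphi K_t=\langle\epsilon'+t^pa',\,a-t^p\epsilon\rangle$, the intersection $K_t\cap\varphi K_t$ is spanned by
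\[
\epsilon'+ta+t^pa'-t^{p+1}\epsilon .
\]
So $K\cap\varphi K\simeq\cO(-p-1)$, and $\deg\lambda=p-1$.
\end{proof}

\subsection{The automorphism}

\begin{proposition}[Lifting the Coxeter element]\label{prop:action}
There is an automorphism $g$ of $\sZ$ of order $m$ which covers $\gamma$ and is the identity on $Z_0$ and on $Z_\infty$.
\end{proposition}

\begin{proof}
The family $\gamma^*\sY$, with its marking composed with $c$, has the same period map as $\sY$.
Since $ch=h$, the class $h$ is ample on both families over $C^\circ$.
By Theorem~\ref{thm:Ogus}~\ref{O2}, there is an automorphism $g$ of $\sY|_{C^\circ}$ which covers $\gamma$ and induces $c$ on $N$.
Uniqueness gives $g^m=1$.

The fibers of $\rho$ are not ruled.
By the theorem of Matsusaka and Mumford \cite{MaMu64}, the birational map $g$ of $\sY$ is thus an isomorphism in codimension one.
It preserves $H$ up to a line bundle from $C$, so it induces an automorphism of $\sZ$.

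Let $g_0$ be the automorphism of the minimal resolution $Y_0$ induced by $g|_{Z_0}$.
Every rational class of $R^\perp$ sufficiently close to $h$ defines the same contraction $\sZ$.
A multiple of it therefore descends to $\sZ$, where its class modulo $\operatorname{Pic}(C)$ is $g$-invariant.
Hence $g_0^*$ is trivial on $R^\perp\subset N^+$.
The lattice $N^+$ is unimodular at every prime dividing the discriminant of $R$, so $g_0^*$ is also trivial on $R^\vee/R$.

On the other hand, $g_0$ permutes the exceptional curves, so it acts on $R$ by an automorphism of the Dynkin diagram.
For the lattices in our table, such automorphisms act faithfully on $R^\vee/R$.
Thus $g_0^*$ is trivial on $\NS(Y_0)$, and $g_0$ is the identity by Theorem~\ref{thm:Ogus}~\ref{O1}.
The same argument applies at $\infty$, with $uR\subset N^-$ in place of $R\subset N^+$.
\end{proof}

\section{The Calabi--Yau threefold}\label{sect:proof}
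Here we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.
Put
\[
X=\sZ/\langle g\rangle,\qquad S=C/\langle\gamma\rangle\simeq\bP^1,\qquad s=t^m,
\]
and let $\pi\colon X\to S$ be the induced morphism.
The variety $X$ is projective, because $\sZ$ is.

\subsection{Smoothness}

\begin{proposition}[The quotient]\label{prop:quotient}
The morphism $\pi$ is flat, $\sZ\simeq X\times_SC$, and $X$ is smooth.
\end{proposition}

\begin{proof}
Over $C^\circ$ the group acts freely on the base, and the assertions are clear.
The two remaining fibers are treated alike, so we work near $t=0$.

Let $A$ be the ring of a $g$-stable affine open set on which $t$ is regular.
It is the direct sum of the eigenspaces of $g$, since $p\nmid m$.
By Proposition~\ref{prop:action}, an eigenvector with eigenvalue different from $1$ is divisible by $t$.
Repeated division gives $A=\bigoplus_{i=0}^{m-1}t^iA^g$, which says that $\sZ\simeq X\times_SC$.
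Flatness follows, and the fiber of $\pi$ over $0$ is $Z_0$.

In particular, $X$ is smooth away from the singular points of $Z_0$.
At such a point it has a formal equation $f+sv(x,y,z,s)=0$, where $f$ is a rational double point with Coxeter number $m$.
Then $\sZ$ is given by $f+t^mv=0$, and $\sY$ is a simultaneous resolution of it.

The first-order marked deformation of $Y_0$ given by $\sY$ is non-trivial, because its period map is the inclusion of $C$.
By \eqref{eq:roots}, the class of an exceptional curve is not in $N$.
By Lemma~\ref{lem:transverse}, this curve does not deform to first order.
Hence the simultaneous resolution is non-trivial modulo $t^2$.
Lemma~\ref{lem:smooth} now shows that $v$ is a unit, so $X$ is smooth at the point.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assertion (3) follows from Proposition~\ref{prop:quotient}.
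Every fiber of $\pi$ is a normal surface with trivial dualizing sheaf and $H^1(\cO)=0$.
Hence there is a line bundle $\mu$ on $S$ with
\[
\omega_{X/S}=\pi^*\mu,\qquad R^1\pi_*\cO_X=0,\qquad R^2\pi_*\cO_X=\mu^{-1}.
\]
The morphism $\sY\to\sZ$ is small, so $\mu$ pulls back to $\lambda$.
By Lemma~\ref{lem:degree}, we get $\deg\mu=(p-1)/m=2$.
Therefore $\omega_X\simeq\cO_X$.
The Leray spectral sequence gives $H^1(\cO_X)=0$ and $H^2(\cO_X)=H^0(\mu^{-1})=0$.
So $X$ is a Calabi--Yau threefold.

The sheaves $R^i\rho_*\bQ_\ell$ are lisse on $\bP^1$, hence constant, and they vanish for odd $i$.
Thus $H^3(\sY,\bQ_\ell)=0$.
The morphism $\sY\to X$ is a generically finite surjection of smooth projective varieties, so pull-back is injective on cohomology.
This proves (1).

The morphism $\pi$ is proper and flat, its fibers are reduced and connected, and a general fiber is simply connected.
The homotopy exact sequence gives $\pi_1(X)=\pi_1(S)=1$.

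Finally, $\sY\to X$ is separable, so it suffices to show that $\sY$ has no non-zero $1$-forms or $2$-forms.
A K3 surface has no non-zero $1$-forms \cite{RS76}, so $\rho_*\Omega^1_{\sY/C}=0$.
Hence $H^0(\Omega^1_\sY)=H^0(\Omega^1_C)=0$, and $\rho_*\Omega_\sY^2$ is the kernel of
\[
\lambda\longrightarrow R^1\rho_*\Omega^1_{\sY/C}\otimes\Omega^1_C .
\]
This map is contraction with the Kodaira--Spencer class, which is non-zero.
Since $\lambda$ is a line bundle and the target is locally free, the map is injective.
This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We use the argument of \cite{Hir99,Sch04}.
Suppose that a formal lifting over $A$ exists.
Since $H^2(\cO_X)=0$, an ample line bundle lifts.
The lifting is therefore the completion of a smooth projective $A$-scheme.
Its relative canonical bundle is trivial, since $H^1(\cO_X)=0$.
As $p$ is not nilpotent in $A$, there is a geometric fiber of characteristic zero.
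This fiber has a non-zero $3$-form, so its third Betti number is at least $2$.
By smooth and proper base change, this contradicts $b_3(X)=0$.
\end{proof}

\begin{thebibliography}{MaMu64}
\bibitem[AZ21]{AZ21} P.~Achinger and M.~Zdanowicz, \emph{Non-liftable Calabi--Yau varieties via Frobenius twists}, 2021.
\bibitem[Art74]{Art74} M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974).
\bibitem[BPZ26]{BPZ26} J.~Baudin, Zs.~Patakfalvi and Y.~Zhang, \emph{Hyperbolicity of moduli spaces of $K$-trivial varieties in positive characteristic}, arXiv:2612.50888.
\bibitem[Bou68]{Bou68} N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres IV--VI}, Hermann, 1968.
\bibitem[BL18]{BL18} D.~Bragg and M.~Lieblich, \emph{Twistor spaces for supersingular K3 surfaces}, preprint, 2018.
\bibitem[CS12]{CS12} S.~Cynk and M.~Sch\"utt, \emph{Non-liftable Calabi--Yau spaces}, Ark. Mat. \textbf{50} (2012).
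\bibitem[CvS09]{CvS09} S.~Cynk and D.~van Straten, \emph{Small resolutions and non-liftable Calabi--Yau threefolds}, Manuscripta Math. \textbf{130} (2009).
\bibitem[Del81]{Del81} P.~Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Lecture Notes in Math. 868, Springer, 1981.
\bibitem[Eke03]{Eke03} T.~Ekedahl, \emph{On non-liftable Calabi--Yau threefolds}, preprint, 2003.
\bibitem[Hir99]{Hir99} M.~Hirokado, \emph{A non-liftable Calabi--Yau threefold in characteristic $3$}, Tohoku Math. J. \textbf{51} (1999).
\bibitem[HIS07]{HIS07} M.~Hirokado, H.~Ito and N.~Saito, \emph{Calabi--Yau threefolds arising from fiber products of rational quasi-elliptic surfaces, I}, Ark. Mat. \textbf{45} (2007).
\bibitem[MM76]{MM76} J.~M.~Masley and H.~L.~Montgomery, \emph{Cyclotomic fields with unique factorization}, J. Reine Angew. Math. \textbf{286/287} (1976).
\bibitem[MaMu64]{MaMu64} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964).
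\bibitem[MB81]{MB81} L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\bP^1$, II}, Ast\'erisque \textbf{86} (1981).
\bibitem[Nik80]{Nik80} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. \textbf{14} (1980).
\bibitem[Ogu79]{Ogu79} A.~Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque \textbf{64} (1979).
\bibitem[Ogu83]{Ogu83} A.~Ogus, \emph{A crystalline Torelli theorem for supersingular K3 surfaces}, Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983.
\bibitem[RS76]{RS76} A.~N.~Rudakov and I.~R.~Shafarevich, \emph{Inseparable morphisms of algebraic surfaces}, Math. USSR-Izv. \textbf{10} (1976).
\bibitem[Scho09]{Schoen09} C.~Schoen, \emph{Desingularized fiber products of semi-stable elliptic surfaces with vanishing third Betti number}, Compos. Math. \textbf{145} (2009).
\bibitem[Schr04]{Sch04} S.~Schr\"oer, \emph{Some Calabi--Yau threefolds with obstructed deformations over the Witt vectors}, Compos. Math. \textbf{140} (2004).
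\bibitem[SD74]{SD74} B.~Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J. Math. \textbf{96} (1974).
\bibitem[SB01]{SB01} N.~I.~Shepherd-Barron, \emph{On simple groups and simple singularities}, Israel J. Math. \textbf{123} (2001).
\bibitem[Slo80]{Slo80} P.~Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, Springer, 1980.
\end{thebibliography}

\end{document}
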